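\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\St}{St}

\title{Colouring face lattices: the lower bound theorem\\ for polyhedral and cubical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach coloured posets to the face lattice of a polyhedral manifold and bound their first homology. It follows that Kalai's inequality $g_2\geq 0$ for convex polytopes holds for all closed connected polyhedral manifolds, and that Jockusch's lower bound conjecture for cubical polytopes is true.
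\end{abstract}

\section*{Introduction}

A simplicial $d$-polytope with $f_0$ vertices has at least $df_0-\binom{d+1}{2}$ edges. This is Barnette's lower bound theorem, and it holds equally for triangulated closed connected $(d-1)$-manifolds \cite{Barnette1,Barnette2}. Using Whiteley's work on rigidity \cite{Whiteley}, Kalai \cite{Kalai} extended it to all convex $d$-polytopes, $d\geq3$, in the form
\begin{equation}\label{eq:g2}
g_2:=f_1+f_{02}-3f_2-df_0+\binom{d+1}{2}\geq 0.
\end{equation}
Here $f_i$ counts the $i$-faces, and $f_{ij}$ counts the incident pairs of an $i$-face and a $j$-face. Both this proof and the one by intersection cohomology \cite{Stanley,Karu} need a convex realisation. Kalai left open whether (\ref{eq:g2}) holds for polyhedral manifolds, or even for polyhedral $3$-spheres. It is the first non-trivial case of Stanley's conjecture \cite{Stanley} that the toric $h$-vector of a Cohen--Macaulay Eulerian lattice is unimodal. For its role in the study of $3$-spheres, see \cite{Bayer,Ziegler}.

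When all the facets are cubes, a stronger inequality is expected. Jockusch \cite{Jockusch} conjectured that the polytopes obtained by repeatedly stacking cubes have the fewest faces for their number of vertices. For edges this says that
\begin{equation}\label{eq:g2c}
g_2^c:=2f_1-(d+1)f_0+2^d\geq 0,
\end{equation}
where $g^c_2$ is an entry of Adin's cubical $g$-vector \cite{Adin}. The preceding entry $g_1^c=f_0-2^d$ is non-negative by work of Blind and Blind \cite{Blind} and Klee \cite{Klee}, and Klee proved (\ref{eq:g2c}) for cubical spheres with $d=5$. See \cite{AKN} for more recent work on these numbers. To our knowledge, both Kalai's question and Jockusch's conjecture have remained open, already for $d=4$. So we ask: is there a substitute for the rigidity matrix that needs no coordinates, and is flexible enough to see both inequalities?

We find one in the homology of coloured posets. Everitt and Turner \cite{ET} showed that Khovanov's cube complex is a small model for a homology theory defined for any poset with $1$ carrying a representation. The motions and stresses of a polytope are also computed by such a theory, with a representation supplied by the geometry. We keep the poset and colour it generically instead. The Euler characteristic does not change, no realisation is needed, and each of (\ref{eq:g2}) and (\ref{eq:g2c}) follows from an upper bound on a first homology group.

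Section 1 describes the lattices we work with, which we call \emph{normal}. They include the face lattices of all closed connected polyhedral manifolds. In Section 2 we define the colourings, and show that their first homology is controlled by combinatorial objects called assignments. These are constructed for surfaces in Section 3. The technical heart of the paper is Section 4, where we construct them in all dimensions by gluing together the stars of the vertices (Theorem \ref{thm:assignment}). In Section 5 we bound the homology (Theorem \ref{thm:homology}) and deduce the following.

\begin{maintheorem}
Let $L$ be a normal lattice of dimension $d\geq 3$. Then $g_2(L)\geq 0$. If $L$ is cubical, then $g_2^c(L)\geq 0$.
\end{maintheorem}

The consequences for other face numbers, including the full statement of Jockusch's conjecture, are recorded in Section 6.

\section{Normal lattices}

Let $L$ be a finite graded lattice with least element $0$ and greatest element $1$. Its elements are called \emph{faces}. The \emph{dimension} of a face is one less than its rank, and the dimension $d$ of $L$ is that of $1$. Faces of dimension $0,1,2,d-2$ and $d-1$ are \emph{vertices}, \emph{edges}, \emph{polygons}, \emph{ridges} and \emph{facets}. If $x\leq y$ we say that $x$ lies in $y$, or that $y$ contains $x$.

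\begin{definition}
The lattice $L$ is \emph{normal} if
\begin{itemize}
\item every interval of length $2$ has exactly four elements, and
\item for every interval $[x,y]$ of length at least $3$, the poset $[x,y]\setminus\{x,y\}$ is connected.
\end{itemize}
A normal lattice is \emph{cubical} if $[0,Q]$ is the face lattice of a $(d-1)$-cube for every facet $Q$. The numbers $g_2(L)$ and $g_2^c(L)$ are given by the formulae in (\ref{eq:g2}) and (\ref{eq:g2c}).
\end{definition}

\begin{example}[Polyhedral manifolds]
Call a regular CW complex \emph{strongly regular} if any two closed cells meet in a closed cell or not at all. By a polyhedral manifold we mean a strongly regular decomposition of a manifold; the cells need not be polytopes. If the manifold is closed and connected of dimension $d-1$, then the cells, with $0$ and $1$ adjoined, form a normal lattice of dimension $d$. The boundary of a convex $d$-polytope is a special case.
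\end{example}

\begin{example}[Gorenstein* lattices]
A Cohen--Macaulay Eulerian lattice is normal. The first condition holds because it is Eulerian, and the second because it is Cohen--Macaulay.
\end{example}

\begin{example}[Why a lattice]
Two $3$-cubes glued along their boundaries form a regular CW $3$-sphere with $g_2=-4$. So the Main Theorem fails without the lattice condition.
\end{example}

From now on $L$ is normal. So are its dual and all of its intervals. Each edge contains exactly two vertices $v,w$, which we call \emph{neighbours}, and we write the edge as $vw=v\vee w$. Each vertex of a polygon lies in exactly two of the polygon's edges. The \emph{degree} of a vertex or polygon is the number of edges incident with it, so that
\[
\sum_{\text{vertices } v}\deg v=2f_1,\qquad \sum_{\text{polygons } G}\deg G=f_{02}.
\]

\begin{lemma}\label{lem:basic}
(i) An interval $[x,y]$ of length $\ell\geq1$ has $\ell$ distinct elements that cover $x$ and whose join is $y$.

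(ii) The vertices and edges of $L$ form a connected graph. Dually, any two facets are joined by a sequence of facets in which consecutive terms share a ridge.
\end{lemma}

\begin{proof}
(i) An element of height at least $2$ in $[x,y]$ covers two distinct elements of the interval, and is their join. By induction, every element is a join of atoms of the interval. Take a maximal chain $x=z_0<\cdots<z_\ell=y$, and atoms $a_j\leq z_j$ with $a_j\not\leq z_{j-1}$. The $a_j$ are distinct and $z_j=z_{j-1}\vee a_j$.

(ii) This is clear for $d\leq 1$. If $d\geq 2$, then by induction the vertices of a face $x\neq0,1$ lie in one component of the graph. Comparable faces give the same component, and $L\setminus\{0,1\}$ is connected.
\end{proof}

In particular, vertices have degree at least $d$. By the dual of (i), polygons have degree at least $3$.

\subsubsection*{Vertex figures and stars.}
Let $v$ be a vertex. The interval $[v,1]$ is a normal lattice of dimension $d-1$. Its vertices, edges and polygons are respectively the edges, polygons and $3$-faces of $L$ that contain $v$. The \emph{star} of $v$ is
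\[
\St(v)=\{x\in L: x\vee v\neq 1\},
\]
the set of all faces of the facets containing $v$.

\section{The homology of an incidence system}

We first recall what we need from \cite{ET}. A \emph{coloured poset} $(P,\cF)$ is a poset with a greatest element $\top$, together with a covariant functor $\cF$ from $P$ to modules, here real vector spaces. Its homology $H_*(P,\cF)$ is computed by the complex with
\[
\cC_0=\cF(\top),\qquad \cC_k=\bigoplus_{x_1<\cdots<x_k<\top}\cF(x_1).
\]
The differential is the alternating sum of the deletions of the $x_i$, with $\cF$ applied when $x_1$ is deleted. For a Boolean lattice $\B$ this agrees with the homology of Khovanov's cube complex, whose $k$-th term is the sum of the colours in corank $k$. If $\B$ is glued from two opposite faces $\B_0$ and $\B_1$, with $\top\in\B_1$, then there is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H_k(\B_1)\to H_k(\B)\to H_{k-1}(\B_0)\to H_{k-1}(\B_1)\to\cdots.
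\end{equation}

\begin{definition}
An \emph{incidence system} $I$ consists of disjoint finite sets $C$ of \emph{cells} and $N$ of \emph{sites}, an incidence relation between them, and a positive integer $r(n)$ for each site $n$. We require that the set $C(n)$ of cells incident with $n$ has at least $r(n)$ elements.
\end{definition}

Order $P=C\cup N\cup\{\top\}$ by putting $c<n$ when $c\in C(n)$, with $\top$ greatest. For each incident pair choose a vector $a_{cn}\in\R^{r(n)}$, so that the coordinates of all these vectors together are algebraically independent over $\mathbb Q$. Colour $P$ by
\[
\cF(c)=\R,\qquad \cF(n)=\R^{r(n)},\qquad \cF(\top)=0,\qquad \cF(c<n):1\mapsto a_{cn},
\]
and write $H_*(I)=H_*(P,\cF)$. Let $D_n\subseteq\R^{C(n)}\subseteq\R^C$ be the space of linear dependencies among the $a_{cn}$ with $c\in C(n)$. Any $r(n)$ of these vectors form a basis, so $\dim D_n=|C(n)|-r(n)$.

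\begin{lemma}\label{lem:sequence}
There is an exact sequence
\[
0\to H_2(I)\to\bigoplus_{n\in N}D_n\to\R^C\to H_1(I)\to 0,
\]
whose middle map is the sum of the inclusions. In particular,
\[
\dim H_2(I)-\dim H_1(I)=\sum_{n\in N}\bigl(|C(n)|-r(n)\bigr)-|C|.
\]
\end{lemma}

\begin{proof}
Up to signs, $\cC_*(P,\cF)$ is the cube complex of the coloured Boolean lattice of rank two
\[
\begin{array}{ccc}
\R^C&\longrightarrow&0\\
\uparrow&&\uparrow\\
\bigoplus_{c<n}\R&\longrightarrow&\bigoplus_n\R^{r(n)}.
\end{array}
\]
Let $\B_0$ be the bottom row and $\B_1$ the top row. The bottom map is onto, with kernel $\bigoplus D_n$. Both rows therefore have homology in degree one only, and (\ref{eq:les}) becomes the sequence stated.
\end{proof}

Thus $H_1(I)$ is spanned by the classes $[c]$ of the cells. At each site $n$, these classes satisfy every linear relation that the $a_{cn}$ do.

\begin{example}[The edge system]\label{ex:edge}
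Let $d\geq3$. The cells of $E(L)$ are the edges of $L$. The sites are the vertices, with $r=d$, and the polygons, with $r=3$. Incidence is that of $L$. Lemma \ref{lem:sequence} gives
\begin{equation}\label{eq:eulerE}
g_2(L)=\dim H_2(E(L))-\dim H_1(E(L))+\binom{d+1}{2}.
\end{equation}
For a convex polytope this poset also has a geometric colouring, where $a_{ev}$ is the direction of $e$, and $a_{eG}$ gives the coordinates of the line of $e$ in the plane of $G$. The dual of $H_1$ is then the space of infinitesimal motions that keep each polygon rigid within its own plane, as studied in \cite{Whiteley,Kalai}. In the generic colouring, the vectors at the two ends of an edge are unrelated.
\end{example}

\begin{example}[The neighbourhood system]\label{ex:nbhd}
The cells of $V(L)$ are the vertices of $L$. For each vertex $v$ there is a site $\bar v$, with $r=d+1$, incident with $v$ and with its neighbours. Lemma \ref{lem:sequence} gives
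\begin{equation}\label{eq:eulerV}
g_2^c(L)=\dim H_2(V(L))-\dim H_1(V(L))+2^d.
\end{equation}
\end{example}

\subsubsection*{Assignments.}
An \emph{assignment} is a partial function $\alpha$ from cells to sites such that $\alpha(c)$ is incident with $c$. A cell $c\in C(n)$ is \emph{free at} $n$ if it is not assigned to $n$: it is either assigned elsewhere or unassigned. The next lemma is a form of the familiar relation between matchings and generic determinants.

\begin{lemma}\label{lem:span}
Let $\alpha$ be an assignment with domain $Y$, and let $Z$ be a set of cells disjoint from $Y$. Suppose that each site $n$ in the image of $\alpha$ has at least $r(n)$ free cells in $Y\cup Z$. Then the classes of the cells of $Y$ lie in the span of the classes of the cells of $Z$.
\end{lemma}

\begin{proof}
For each such $n$ choose a set $B_n\subseteq Y\cup Z$ of $r(n)$ cells free at $n$. If $\alpha(c)=n$, write $a_{cn}=\sum_{b\in B_n}t_{cb}\,a_{bn}$, and put $t_{cb}=0$ for $b\notin B_n$. Then $[c]=\sum_b t_{cb}[b]$. It suffices to show that $\mathrm{Id}-T$ is invertible, where $T=(t_{cb})_{c,b\in Y}$.

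By Cramer's rule, $\det(\mathrm{Id}-T)$ is a rational function over $\mathbb Q$ of the coordinates. Its denominator involves only the vectors $a_{bn}$ with $b\in B_n$, and none of these is of the form $a_{c\,\alpha(c)}$. We may therefore specialise every $a_{c\,\alpha(c)}$ to zero, which gives $T=0$. So the rational function is not identically zero, and it does not vanish at algebraically independent values.
\end{proof}

\section{Assignments on a surface}

In this section and the next, an assignment \emph{on} $L$ means an assignment for the edge system $E(L)$. Lemma \ref{lem:span} asks only for enough free edges. To make an induction work we ask for a little more.

\begin{definition}
An assignment on a normal lattice of dimension $d\geq 3$ is \emph{admissible} if
\begin{itemize}
\item every polygon has at least $3$ free edges, and
\item every vertex has at least $d$ free edges, and the join of its free edges is $1$.
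\end{itemize}
\end{definition}

When $d=3$ the condition on joins is automatic, since three edges at a vertex never lie in one polygon. For the $2$-sphere, admissible assignments are close relatives of the orientations by which Felsner \cite{Felsner} encodes Schnyder woods. We need them on any surface, and with a particular choice of exceptional edges.

\begin{proposition}\label{prop:surface}
Let $d=3$, let $v$ be a vertex, and let $G_1,G_2,G_3$ be distinct polygons containing $v$. There is an admissible assignment whose domain is the set of edges incident with none of $v,G_1,G_2,G_3$.
\end{proposition}

\begin{proof}
We form a $2$-complex $\Sigma$. Its \emph{nodes} are the sites, that is, the vertices and polygons of $L$. Its \emph{sides} join each polygon to the vertices it contains, and form a simple bipartite graph. For each edge $e$ of $L$ there is a \emph{quadrangle} $\square_e$, whose nodes are the two vertices and two polygons incident with $e$. A node $n$ lies in $\deg n\geq3$ quadrangles, and a side lies in exactly two.

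Applying Lemma \ref{lem:basic}(ii) to $L$ and to its vertex figures, we see that any two quadrangles are joined by a sequence in which consecutive terms share a side. Hence the only non-zero $2$-cycle mod $2$ is the sum of all the quadrangles.

For a set $X$ of nodes, let $\Sigma_X$ be the subcomplex of all nodes, sides and quadrangles whose nodes lie in $X$. Let it have $s(X)$ sides and $q(X)$ quadrangles. We must assign the stated edges so that each site $n$ receives at most $\deg n-3$ of them. By Hall's marriage theorem it suffices to prove that
\[
\delta(X):=\sum_{n\in X}(\deg n-3)-q(X)\geq0
\]
whenever $X$ contains none of $v,G_1,G_2,G_3$. As $\delta$ is additive over the components of $\Sigma_X$, we may assume that $\Sigma_X$ is non-empty and connected. It carries no non-zero $2$-cycle mod $2$, so its Euler characteristic $\chi=|X|-s(X)+q(X)$ is at most $1$.

Let $q_1$, $q_2$ and $q_2'$ count the quadrangles that meet $X$ in exactly one node, exactly two adjacent nodes, and exactly two opposite nodes. Substitute $|X|=\chi+s(X)-q(X)$ in $\delta(X)$, and count $\sum\deg n$ and $2s(X)$ quadrangle by quadrangle. Those with three or four nodes in $X$ contribute zero, leaving
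\[
\delta(X)=q_1+\tfrac12q_2+2q_2'-3\chi.
\]
So it is enough to show that $2q_1+q_2\geq 6$.

Delete the nodes of $X$ from the graph of $\Sigma$, and let $M$ be the node set of the component containing $v,G_1,G_2,G_3$. The even number $\ell=2s(M)-4q(M)$ counts the pairs consisting of a side of $\Sigma_M$ and a quadrangle on that side that is not in $\Sigma_M$. Such a quadrangle must meet $X$, and it does so in one node or in two adjacent nodes. Hence $\ell\leq 2q_1+q_2$.

Suppose that $\ell\leq4$. Since $s(M)\geq3$, we have $q(M)>0$. Since $X$ is non-empty, some quadrangle is not in $\Sigma_M$. The mod $2$ boundary of the sum of the quadrangles of $\Sigma_M$ is therefore a non-zero $1$-cycle, each of whose sides contributes $1$ to $\ell$. It must be a circuit of length four, and every side of $\Sigma_M$ must lie in a quadrangle of $\Sigma_M$.

The circuit consists of two polygons with two common vertices. As $L$ is a lattice, these polygons meet in an edge $e$, and the circuit is the boundary of $\square_e$. So $\Sigma_M$ contains either $\square_e$ and no other quadrangle, or every quadrangle except $\square_e$. In the first case $\Sigma_M=\square_e$, and $M$ contains only two polygons. In the second, $M$ contains every node. Both are impossible, so $\ell\geq6$.
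\end{proof}

\section{An assignment obtained by gluing stars}

We now pass to arbitrary dimension. The plan is to treat the star of a vertex using its vertex figure, and then to glue the stars together along the graph. For simplicial manifolds this plan goes back to Barnette \cite{Barnette2}, Gromov \cite[\S2.4.10]{Gromov} and Kalai \cite{Kalai}. The new difficulty is that a star has vertices far from its centre, and the condition on joins is there to handle them.

\begin{theorem}\label{thm:assignment}
Let $L$ be a normal lattice of dimension $d\geq3$, let $u$ be a vertex, and let $Q$ be a facet containing $u$. There is an admissible assignment on $L$ with at most $\binom{d+1}{2}$ unassigned edges, each of which belongs to $\St(u)$ and has a vertex in $Q$.
\end{theorem}

The proof is by induction on $d$, and we postpone it until we have dealt with a single star. Fix a vertex $v$. If $G$ is a polygon containing the edge $vw$, write $e(G,w)$ for the other edge of $G$ at $w$. It does not contain $v$.

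\begin{proposition}\label{prop:star}
Let $d\geq 4$, and assume Theorem \ref{thm:assignment} in smaller dimensions. Let $\beta$ be an admissible assignment on $[v,1]$. For each polygon $G>v$ that $\beta$ leaves unassigned, choose a neighbour $w_G$ of $v$ in $G$. Then there is an assignment $\gamma$ on $L$ with the following properties.
\begin{enumerate}
\item Its domain consists of the edges of $\St(v)$ that do not contain $v$, apart from the edges $e(G,w_G)$. Its values lie in $\St(v)$.
\item Every polygon has at least $3$ free edges.
\item Let $w\neq v$ be a vertex of $\St(v)$, and let $A_w$ be the set of edges of $\St(v)$ that are free at $w$. If $v\vee w$ is a facet, then $|A_w|\geq d-1$ and $\bigvee A_w=v\vee w$. Otherwise $|A_w|\geq d$ and $\bigvee A_w=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
In terms of $L$, the function $\beta$ sends a polygon $G>v$ in its domain either to an edge $vw<G$ or to a $3$-face $F>G$. We choose an admissible assignment $\alpha_F$ on $[0,F]$ for each face $F>v$ with $3\leq\dim F\leq d-1$.
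\begin{itemize}
\item If $\dim F=3$, there are three polygons between $v$ and $F$ that $\beta$ does not send to $F$. Take $\alpha_F$ from Proposition \ref{prop:surface}, applied to $v$ and these three.
\item If $\dim F\geq4$, take $\alpha_F$ from Theorem \ref{thm:assignment}, with $u=v$.
\end{itemize}
Call $e\vee v$ the \emph{carrier} of an edge $e$. In both cases $\alpha_F$ assigns every edge with carrier $F$. If $\dim F=3$, it also assigns every edge whose carrier is a polygon $G$ with $\beta(G)=F$.

An edge $e\in\St(v)$ not containing $v$ has a carrier of dimension between $2$ and $d-1$. We define $\gamma$ by four rules.
\begin{itemize}
\item[(a)] If the carrier $F$ of $e$ has dimension at least $3$, then $\gamma(e)=\alpha_F(e)$.
\item[(b)] If the carrier of $e$ is a polygon $G$, and $\beta(G)$ is a $3$-face $F$, then $\gamma(e)=\alpha_F(e)$.
\item[(c)] If $\beta(G)$ is an edge $vw$, then $e(G,w)$ is assigned to $w$, and all other edges with carrier $G$ are assigned to $G$.
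\item[(d)] If $\beta(G)$ is undefined, then $e(G,w_G)$ is unassigned, and all other edges with carrier $G$ are assigned to $G$.
\end{itemize}
In (a) and (b) we say that $F$ \emph{governs} $e$. Property 1 is clear.

For property 2, we need only consider a polygon $G\in\St(v)$. Suppose that $G$ contains $v$. The edges assigned to $G$ then have carrier $G$. Under (b), they are among those that $\alpha_F$ assigns to $G$. Under (c) or (d), the two edges at $v$ and one more are free.

Suppose instead that $G$ does not contain $v$, so that $F=G\vee v$ has dimension at least $3$. An edge assigned to $G$ is governed by some face $F'\geq F$. Under (a), $F'$ is the carrier of an edge of $G$, so $F'\leq F$. Under (b), $\dim F'=3$. Either way $F'=F$, and the edges assigned to $G$ are again among those that $\alpha_F$ assigns to it. This proves property 2.

For property 3, put $H=v\vee w$ and $h=\dim H$, so that $1\leq h\leq d-1$. The carrier of an edge $e$ at $w$ is $e\vee H$. We will use the following observation.

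\begin{quote}
$(*)$ If $h\geq2$ and $F\neq1$ covers $H$, then $A_w$ contains an edge $e_F$ with carrier $F$.
\end{quote}

\noindent Indeed, the edges free at $w$ under $\alpha_F$ have join $F$, so one of them is not in $H$. This edge has carrier $F$, and so is governed by $F$. Note also that, by Lemma \ref{lem:basic}(i), at least $d-h$ faces cover $H$, and their join is $1$.

\subsubsection*{The case $h\geq3$.}
Every edge of $H$ at $w$ has carrier $H$, and is governed by $H$. So $A_w$ contains at least $h$ edges of $H$, with join $H$. If $H$ is a facet, then every edge of $\St(v)$ at $w$ lies in $H$, and we are done. If not, $(*)$ supplies at least $d-h$ further edges. Since $H\vee e_F=F$, the join of $A_w$ is $1$.

\subsubsection*{The case $h=2$.}
If $\beta$ does not send $H$ to a $3$-face, then rule (c) or (d) applies to $H$. As $w$ is not a neighbour of $v$, both edges of $H$ at $w$ are free there, and their join is $H$. We add the edges $e_F$ as before.

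If $\beta(H)$ is a $3$-face $F_0$, then every edge of $F_0$ at $w$ has carrier $H$ or $F_0$, and is governed by $F_0$. So $A_w$ contains at least three edges of $F_0$, with join $F_0$. The $e_F$ with $F\neq F_0$ give at least $d-3$ more, and again the join is $1$.

\subsubsection*{The case $h=1$.}
Here $H=vw$ is an unassigned edge, so $H\in A_w$. Let $m$ be the number of polygons $G>H$. For each of them, $e(G,w)$ is the only edge at $w$ with carrier $G$. For a $3$-face $F>H$, let $k_F$ be the number of edges at $w$ with carrier $F$. In all, $1+m+\sum k_F$ edges at $w$ have a carrier of dimension at most $3$, and they belong to $\St(v)$.

Exactly two polygons lie between $H$ and $F$, so $F$ has $k_F+3$ edges at $w$. Hence $\alpha_F$ assigns at most $k_F$ edges to $w$. Since $\beta$ is admissible, rule (c) assigns at most $m-(d-1)$ edges to $w$. At least $d$ of the edges just counted are therefore free at $w$.

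It remains to show that $J=\bigvee A_w$ is $1$. By the admissibility of $\beta$, the polygons $G>H$ that $\beta$ does not send to $H$ have join $1$. So it suffices to show that each such $G$ lies in $J$.

If $\beta$ does not send $G$ to a $3$-face, then $e(G,w)$ is free at $w$ by (c) or (d), and $G=H\vee e(G,w)\leq J$. If $\beta(G)$ is a $3$-face $F$, let $G'$ be the other polygon between $H$ and $F$. Under $\alpha_F$ at least three edges are free at $w$. One of them, say $e$, is neither $H$ nor $e(G',w)$. Its carrier is $G$ or $F$, so it is governed by $F$, and belongs to $A_w$. Thus $G\leq H\vee e\leq J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:assignment}]
Suppose first that $d=3$. Let $G_1=Q$, and let $G_2,G_3$ be the other polygons on the two edges of $Q$ at $u$. They are distinct, because these two edges have join $Q$. Each $G_i$ contains an edge $uw_i$ of $Q$. Take the assignment of Proposition \ref{prop:surface} with $v=u$, which assigns nothing to $u$ or to the $G_i$. Assign all but three of the edges at $u$ to $u$. Assign to $G_i$ those of its edges that do not contain $u$, except for $e(G_i,w_i)$. An edge not containing $u$ lies in at most one $G_i$, so this is well defined. The result is admissible, and its six unassigned edges are as required.

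Now let $d\geq4$. By Lemma \ref{lem:basic}(ii) we may list the vertices as $u=v_1,v_2,\ldots$, so that each $v_i$ with $i>1$ has a neighbour $v_{p(i)}$ with $p(i)<i$. Put $S_i=\St(v_i)$. We construct an assignment $\gamma_i$ for each star.

For $i=1$, apply the theorem to $[u,1]$, with the facet $Q$ and any edge of $Q$ at $u$. We get an admissible $\beta$ that leaves at most $\binom d2$ polygons $G>u$ unassigned, each containing an edge $uw_G$ of $Q$. Apply Proposition \ref{prop:star} with these $w_G$. Then choose $d$ edges at $u$ with join $1$, and assign the other edges at $u$ to $u$. The resulting $\gamma_1$ leaves at most $d+\binom d2=\binom{d+1}2$ edges of $S_1$ unassigned, each with a vertex in $Q$.

For $i>1$, apply the theorem to $[v_i,1]$, with the edge $v_iv_{p(i)}$ as its distinguished vertex. Every unassigned polygon $G>v_i$ satisfies $G\vee v_{p(i)}\neq1$, and so belongs to $S_{p(i)}$. Apply Proposition \ref{prop:star} with any choice of the $w_G$, and then assign all the edges at $v_i$ to $v_i$. The resulting $\gamma_i$ assigns every edge of $S_i\setminus S_{p(i)}$.

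The extra assignments to $v_i$ do not affect properties 2 and 3 of Proposition \ref{prop:star}. We glue the $\gamma_i$ by setting
\[
\alpha(e)=\gamma_i(e),\qquad\text{where $i$ is least with $e\in S_i$.}
\]
The unassigned edges of $\alpha$ are the edges of $S_1$ left unassigned by $\gamma_1$. It remains to check that $\alpha$ is admissible.

Let $G$ be a polygon, and let $i$ be least with $G\in S_i$. No $\gamma_j$ with $j<i$ takes the value $G$, and no $\gamma_j$ with $j>i$ is used on an edge of $G$. The edges that $\alpha$ assigns to $G$ are therefore among those that $\gamma_i$ assigns to it, and three are free.

All the edges at $u$ belong to $S_1$, so the condition at $u$ holds by construction. Let $w=v_t$ with $t>1$, and let $i$ be least with $w\in S_i$. Then $i\leq p(t)<t$, so $w\neq v_i$. No edge at $w$ belongs to a star before $S_i$, so $\alpha$ agrees with $\gamma_i$ on the edges of $S_i$ at $w$. If $v_i\vee w$ is not a facet, then property 3 gives what we need.

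Suppose that $R=v_i\vee w$ is a facet. Then at least $d-1$ edges of $R$ are free at $w$, with join $R$, and we need one free edge outside $R$. By property 3 for the neighbour $v_{p(t)}$, the star $S_{p(t)}$ contains an edge at $w$ outside $R$. Let $j\leq p(t)$ be least such that $S_j$ contains such an edge. Again $w\neq v_j$.

The edges of $S_j$ that are free at $w$ under $\gamma_j$ have join $1$, or have join a facet $R'=v_j\vee w$. In the second case all the edges of $S_j$ at $w$ lie in $R'$, so $R'\neq R$. In both cases one of these free edges $e$ is outside $R$. By the choice of $j$, it belongs to no earlier star. Hence $\alpha$ agrees with $\gamma_j$ on $e$, and $e$ is free at $w$.
\end{proof}

\section{Two bounds for the first homology}

We return to the coloured posets of Examples \ref{ex:edge} and \ref{ex:nbhd}. For the edge system, Theorem \ref{thm:assignment} is used once. For the neighbourhood system it is used in every vertex figure, and the resulting local assignments need not be compatible. Passing to homology lets us combine them all the same.

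\begin{theorem}\label{thm:homology}
Let $L$ be a normal lattice of dimension $d$.
\begin{enumerate}
\item If $d\geq3$, then $\dim H_1(E(L))\leq\binom{d+1}{2}$.
\item If $d\geq4$ and $L$ is cubical, then $\dim H_1(V(L))\leq 2^d$.
\end{enumerate}
\end{theorem}

The second part rests on a propagation lemma. Let $W$ be a subspace of $H_1(V(L))$. Call a vertex $v$ \emph{settled} if $W$ contains $[v]$ and the classes of all the neighbours of $v$. Any $d+1$ of the vectors $a_{c\bar v}$ form a basis. So $v$ is settled as soon as $d+1$ of the cells incident with $\bar v$ have their classes in $W$.

\begin{lemma}\label{lem:propagate}
Let $L$ be cubical with $d\geq4$. If every vertex of a facet $Q$ is settled, then so is every neighbour of a vertex of $Q$.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $Q$. Each polygon $G>v$ is a square, and we write $x_G$ for its vertex opposite $v$. Since $v\vee x_G=G$, the $x_G$ are distinct, and none of them is $v$ or a neighbour of $v$.

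Apply Theorem \ref{thm:assignment} to $[v,1]$ and its facet $Q$. This gives an admissible assignment $\beta$ such that every unassigned square $G>v$ contains an edge $vw$ of $Q$. For such a square, $x_G$ is a neighbour of the settled vertex $w$, so $[x_G]\in W$. Let $Z$ consist of these $x_G$, together with $v$ and its neighbours. All the cells of $Z$ have their classes in $W$.

The $3$-faces of $L$ are cubes, so the polygons of $[v,1]$ are triangles, and $\beta$ assigns nothing to them. Every other square $G>v$ is therefore sent to an edge $\beta(G)=vw$. Define an assignment for $V(L)$ by $\alpha(x_G)=\bar w$, and let $Y$ be its domain.

Let $w$ be any neighbour of $v$. At least $d-1$ squares $G>vw$ are not sent to $vw$ by $\beta$. Their vertices $x_G$, together with $v$ and $w$, give $d+1$ cells of $Y\cup Z$ that are free at $\bar w$. By Lemma \ref{lem:span}, all the cells of $Y$ have their classes in $W$. The same $d+1$ cells now show that $w$ is settled.
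\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
For the first part, apply Lemma \ref{lem:span} to the assignment of Theorem \ref{thm:assignment}, with $Z$ the set of unassigned edges. The classes of these edges span $H_1(E(L))$.

For the second part, fix a facet $Q_0$. Each of its $2^{d-1}$ vertices has $d-1$ neighbours in $Q_0$, and has degree at least $d$. Choose one further neighbour for each. Let $W$ be spanned by the classes of the vertices of $Q_0$ and of the chosen neighbours. Then $\dim W\leq2^d$, and every vertex of $Q_0$ is settled.

Suppose that all the vertices of a facet $Q$ are settled, and that the facet $Q'$ shares a ridge with $Q$. As $Q'$ is a cube, each of its vertices lies in the ridge or has a neighbour there. By Lemma \ref{lem:propagate} they are all settled. Lemma \ref{lem:basic}(ii) now shows that every vertex of $L$ is settled, so $W=H_1(V(L))$.
\end{proof}

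\begin{proof}[Proof of the Main Theorem]
By (\ref{eq:eulerE}) and Theorem \ref{thm:homology},
\[
g_2(L)\geq\dim H_2(E(L))\geq0.
\]
If $L$ is cubical and $d\geq4$, then (\ref{eq:eulerV}) gives $g_2^c(L)\geq\dim H_2(V(L))\geq0$ in the same way. If $L$ is cubical and $d=3$, then $f_{02}=2f_1=4f_2$, so that $g_2^c(L)=\frac43g_2(L)\geq0$.
\end{proof}

Both inequalities are sharp in every dimension. Stacked simplicial polytopes have $g_2=0$, and the polytopes obtained by stacking cubes have $g_2^c=0$.

\section{Face numbers}

We end by putting the Main Theorem into the forms in which the questions are usually stated. The toric $h$-vector of an Eulerian lattice of dimension $d\geq4$ satisfies $h_1-h_0=f_0-d-1$ and $h_2-h_1=g_2$; see \cite{Stanley,Kalai}. With Lemma \ref{lem:basic}(i), this gives the first two steps of Stanley's conjecture. We make no claim about the later ones.

\begin{corollary}
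The toric $h$-vector of a Cohen--Macaulay Eulerian lattice of dimension $d\geq4$ satisfies $h_0\leq h_1\leq h_2$.
\end{corollary}

For $d=4$ we recover, without convexity, two inequalities known for $4$-polytopes \cite{Bayer}. The second is the statement that the fatness of \cite{Ziegler} is at least $5/2$.

\begin{corollary}
Every strongly regular decomposition of a closed connected $3$-manifold satisfies
\[
f_{03}\geq3f_0+3f_3-10\qquad\text{and}\qquad 2(f_1+f_2)\geq5(f_0+f_3)-10.
\]
\end{corollary}

\begin{proof}
We have $f_0-f_1+f_2-f_3=0$. Summing Euler's relation over the vertex figures gives $2f_1-f_{02}+f_{03}=2f_0$. Hence $g_2=f_{03}-3f_0-3f_3+10$, and the first inequality follows.

Each vertex of a facet lies in at least three of the facet's edges, so $3f_{03}\leq2f_{13}$. Since $f_{13}=f_{12}=f_{02}$, this gives
\[
f_{03}\leq4(f_1-f_0)=2(f_1+f_2-f_0-f_3).
\]
Combining this with the first inequality gives the second.
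\end{proof}

Finally, put $c_k=\binom{d-1}{k-1}$ for $1\leq k\leq d-2$, and $c_{d-1}=d-2$. Stacking a cube on a facet of a cubical $d$-polytope increases $f_0$ by $2^{d-1}$, and increases $f_k$ by $2^{d-1-k}\bigl(\binom dk+c_k\bigr)$. The polytopes obtained in this way from the $d$-cube therefore attain equality in the following bounds, which are those of Jockusch's conjecture.

\begin{corollary}
Let $d\geq3$. Every cubical normal lattice of dimension $d$, and in particular every cubical $d$-polytope, satisfies
\[
f_k\geq2^{d-k}\binom dk+2^{-k}\left(\binom dk+c_k\right)\bigl(f_0-2^d\bigr)\qquad(1\leq k\leq d-1).
\]
\end{corollary}

\begin{proof}
Each $[v,1]$ is the face lattice of a normal simplicial pseudomanifold of dimension $d-2$ with $\deg v$ vertices. The simplicial lower bound theorem \cite{Barnette2,Tay} says that it has at least as many faces of each dimension as the boundary of a stacked $(d-1)$-polytope with the same number of vertices. (For $d=3$ it is a cycle, and this is trivial.) Thus $v$ lies in at least $\binom dk+c_k(\deg v-d)$ faces of $L$ of dimension $k$. Summing over $v$ and using $g_2^c\geq0$, we get
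\[
2^kf_k\geq\binom dkf_0+c_k(2f_1-df_0)\geq\binom dkf_0+c_k\bigl(f_0-2^d\bigr),
\]
which is the bound stated.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adin} R. M. Adin, \emph{A new cubical $h$-vector}, Discrete Math. \textbf{157} (1996), 3--14.

\bibitem{AKN} R. M. Adin, D. Kalmanovich and E. Nevo, \emph{On the cone of $f$-vectors of cubical polytopes}, Proc. Amer. Math. Soc. \textbf{147} (2019), 1851--1866.

\bibitem{Barnette1} D. Barnette, \emph{A proof of the lower bound conjecture for convex polytopes}, Pacific J. Math. \textbf{46} (1973), 349--354.

\bibitem{Barnette2} D. Barnette, \emph{Graph theorems for manifolds}, Israel J. Math. \textbf{16} (1973), 62--72.

\bibitem{Bayer} M. M. Bayer, \emph{The extended $f$-vectors of $4$-polytopes}, J. Combin. Theory Ser. A \textbf{44} (1987), 141--151.

\bibitem{Blind} G. Blind and R. Blind, \emph{Convex polytopes without triangular faces}, Israel J. Math. \textbf{71} (1990), 129--134.

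\bibitem{ET} B. Everitt and P. Turner, \emph{Homology of coloured posets: a generalisation of Khovanov's cube construction}, J. Algebra \textbf{322} (2009), 429--448; arXiv:0711.0103.

\bibitem{Felsner} S. Felsner, \emph{Lattice structures from planar graphs}, Electron. J. Combin. \textbf{11} (2004), R15.

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Jockusch} W. Jockusch, \emph{The lower and upper bound problems for cubical polytopes}, Discrete Comput. Geom. \textbf{9} (1993), 159--163.

\bibitem{Kalai} G. Kalai, \emph{Rigidity and the lower bound theorem I}, Invent. Math. \textbf{88} (1987), 125--151.

\bibitem{Karu} K. Karu, \emph{Hard Lefschetz theorem for nonrational polytopes}, Invent. Math. \textbf{157} (2004), 419--447.

\bibitem{Klee} S. Klee, \emph{Lower bounds for cubical pseudomanifolds}, Discrete Comput. Geom. \textbf{46} (2011), 212--222.

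\bibitem{Stanley} R. P. Stanley, \emph{Generalized $h$-vectors, intersection cohomology of toric varieties, and related results}, Adv. Stud. Pure Math. \textbf{11} (1987), 187--213.

\bibitem{Tay} T.-S. Tay, \emph{Lower-bound theorems for pseudomanifolds}, Discrete Comput. Geom. \textbf{13} (1995), 203--216.

\bibitem{Whiteley} W. Whiteley, \emph{Infinitesimally rigid polyhedra I: statics of frameworks}, Trans. Amer. Math. Soc. \textbf{285} (1984), 431--465.

\bibitem{Ziegler} G. M. Ziegler, \emph{Face numbers of $4$-polytopes and $3$-spheres}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), vol. III, 625--634.

\end{thebibliography}

\end{document}
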